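\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\renewcommand{\O}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Sharp uniform bounds for strongly $F$-regular threefolds}
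\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all primes $p$ larger than an absolute constant, a three dimensional Kawamata log terminal singularity of characteristic $p$ is strongly $F$-regular as soon as its normalized volume exceeds $36/p^2$. The bound is attained by $x^2+y^3+z^6+w^p=0$, which is not $F$-pure for $p\equiv 5 \pmod 6$. We obtain the same bound for the anticanonical volume of log del Pezzo surfaces which are not globally $F$-regular, and bounds of the same order for pairs with hyperstandard coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Birational geometry in positive characteristic uses two classes of mild singularities. The minimal model program produces Kawamata log terminal (klt) singularities, while arguments with the Frobenius morphism require strongly $F$-regular ones. Hara \cite{Hara98a} showed that the two classes agree for surfaces if $p>5$. Cascini, Gongyo and Schwede \cite{CGS} proved the same for two dimensional pairs, once $p$ exceeds a constant determined by the coefficients of the boundary.

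In dimension three no such constant exists. Cascini, Tanaka and Witaszek \cite{CTWb} found, in every characteristic, klt threefolds which are not $F$-pure and klt del Pezzo surfaces which are not globally $F$-split. Later work has therefore looked for substitutes. In large characteristic a log del Pezzo surface is globally $F$-regular or has a liftable log resolution \cite{CTWa}, and klt threefold singularities are rational \cite{HW,ABL} and, in the $\Q$-factorial case, quasi-$F$-split \cite{KTTWYY}.

In this paper we return to strong $F$-regularity itself and determine how degenerate a klt threefold must be for it to fail. The answer is given by Li's normalized volume $\nvol(x,X,B)$ (see Definition \ref{d_vol}).

\begin{theorem}\label{t_main}
Let $I\subseteq(0,1)\cap\Q$ be a finite set. There are constants $p_0$ and $C$, depending only on $I$, with the following property. Let $(X,B)$ be a three dimensional klt pair over an algebraically closed field of characteristic $p>p_0$, with coefficients in $D(I)$ (see Definition \ref{d_hyper}), and let $x\in X$ be a closed point. If
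\[
\nvol(x,X,B)>\frac{C}{p^2},
\]
then $(X,B)$ is strongly $F$-regular at $x$. If $B$ has standard coefficients, for instance if $B=0$, then one can take $C=36$.
\end{theorem}

There is no hypothesis on the multiplicity, the embedding dimension or the Cartier index. Both the exponent and the constant $36$ are optimal: for every prime $p\ge 11$ with $p\equiv5\pmod 6$, the singularity
\[
x^2+y^3+z^6+w^p=0
\]
is klt, is not $F$-pure, and has normalized volume exactly $36/p^2$ (Example \ref{e_three}).

\medskip

Theorem \ref{t_main} is deduced from a refinement of the following global statement, which also identifies the source of the failure.

\begin{theorem}\label{t_dp}
Let $I\subseteq(0,1)\cap\Q$ be a finite set. There are constants $p_0$ and $C$, depending only on $I$, with the following property. Let $(S,\Delta)$ be a two dimensional log Fano pair over an algebraically closed field of characteristic $p>p_0$, with coefficients in $D(I)$, which is not globally $F$-regular. Then:
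\begin{enumerate}
\item $(S,\Delta)$ is weakly exceptional.
\item For some effective $D\sim_\Q-(K_S+\Delta)$, the pair $(S,\Delta+D)$ is crepant birational to a plt pair $(W,Z+\Theta)$ such that $Z$ is an ample curve, $(Z,\Diff_Z\Theta)$ is not globally $F$-split, and the log discrepancy of $Z$ with respect to $(S,\Delta)$ is at most $C/p$.
\item $(K_S+\Delta)^2\le C/p^2$. If $\Delta$ has standard coefficients, then $(K_S+\Delta)^2\le 36/p^2$.
\end{enumerate}
\end{theorem}

The constant $p_0$ comes from Alexeev's boundedness theorem and is not effective. Our argument does not treat dimension four or higher.

The closest earlier work is \cite{CTWa}. We take from it the treatment of $\varepsilon$-klt surfaces, and the strategy of extracting a curve of small log discrepancy and running a minimal model program. The reduction of $F$-regularity to curves goes back to \cite{Hara98a,HX,CGS}. Liu and Pande \cite{LP} single out weakly exceptional threefold singularities in a similar way in their study of the limit $F$-signature. Estimates of order $1/p$ for $F$-thresholds of a fixed ideal are due to Musta\c t\u a and Zhang \cite{MZ}, and we compute the constant with the differentiation argument used by Bhatt and Singh \cite{BS}.

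What is new is the passage from such estimates to the surfaces of Theorem \ref{t_dp}, which are unbounded. It rests on two facts. The polarization $-(K_S+\Delta)$ is very close to a multiple of $Z$ (Lemma \ref{l_tau}), and the Fano index of $(S,\Delta)$ is controlled by the degree of a cover of $W$ (Lemma \ref{l_index}).

\medskip

Section \ref{s_prelim} collects the results that we quote. Section \ref{s_cy} treats the special case of the pairs $(W,Z+\Theta)$. In Section \ref{s_dp} we reduce all log del Pezzo pairs to this case and prove Theorem \ref{t_dp}. Section \ref{s_local} contains the proof of Theorem \ref{t_main}, and Section \ref{s_sharp} shows that the bounds are sharp.

\section{Preliminary results}\label{s_prelim}

Throughout, $k$ is an algebraically closed field of characteristic $p>5$, and $q=p^e$. Boundaries are effective $\Q$-divisors. We follow \cite{Kol13} for the singularities of pairs, and $a(E,X,B)$ denotes the log discrepancy. A projective pair $(S,\Delta)$ is \emph{log Fano} if it is klt and $-(K_S+\Delta)$ is ample. It is \emph{weakly exceptional} if moreover $(S,\Delta+D)$ is log canonical for every effective $D\sim_\Q-(K_S+\Delta)$. We use the same letter for a prime divisor and its birational transforms when no confusion can arise.

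\begin{definition}[Hyperstandard set]\label{d_hyper}
For $I\subseteq[0,1]$, let $I_+$ be the set of finite sums of elements of $I$, the empty sum included, which are at most $1$. Put
\[
D(I)=\Big\{\frac{m-1+f}{m}\ \Big|\ m\ge1,\ f\in I_+\Big\}.
\]
The elements of $D(\emptyset)$ are the \emph{standard coefficients}.
\end{definition}

If $I$ is finite, then $D(I)\cap[0,1-\varepsilon]$ is finite for every $\varepsilon>0$. Moreover $D(D(I))=D(I)\cup\{1\}$, and the different of a log canonical pair with coefficients in $D(I)\cup\{1\}$ again has coefficients in this set \cite[Lemmas 4.3 and 4.4]{MP}.

\subsection{Frobenius splittings}

A normal projective pair $(V,B)$ is \emph{globally $F$-split} if $\O_V\to F^e_*\O_V(\lceil(q-1)B\rceil)$ splits for some $e\ge1$. It is \emph{globally $F$-regular} if for every effective divisor $H$ the map $\O_V\to F^e_*\O_V(\lceil(q-1)B\rceil+H)$ splits for some $e\ge 1$. For affine $V$ the latter condition defines strong $F$-regularity. See \cite{SS}.

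We describe splittings in terms of the function field $K=k(V)$. Let $\omega_K$ be the space of rational top forms and let $\mathcal C$ be the Cartier operator. An element $\theta\in\omega_K^{\otimes(1-q)}$ defines a $p^{-e}$-linear map
\[
\phi_\theta\colon K\to K,\qquad \phi_\theta(u)=\mathcal C^e(u\,\theta\,\omega^q)/\omega,
\]
which is independent of $0\neq\omega\in\omega_K$. We call $\theta$ a \emph{splitting} if $\phi_\theta(1)=1$. For $\theta\ne0$ we put $B_\theta=\Div(\theta)/(q-1)$ on each normal model of $K$. The divisors $K_V+B_\theta\sim_\Q0$ on different models are crepant to each other. The following facts are standard.

\begin{itemize}
\item[(F1)] $(V,B)$ is globally $F$-split if and only if there is a splitting $\theta$ with $B_\theta\ge B$. By iterating $\phi_\theta$, we may replace $e$ by any multiple without changing $B_\theta$.
\item[(F2)] If $B_\theta\ge0$ on $V$, then $\phi_\theta(1)\in H^0(V,\O_V)=k$. If also a prime divisor $Z$ has coefficient one in $B_\theta$, then the residue $\theta_Z$ of $\theta$ along $Z$ satisfies $\phi_{\theta_Z}(1)=\phi_\theta(1)$, and $B_{\theta_Z}$ is the different of $B_\theta-Z$ on the normalization of $Z$ (cf.\ \cite{Das}).
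\item[(F3)] If $K'/K$ is a finite separable extension, then $\theta$ is a splitting if and only if its pull-back to $K'$ is.
\end{itemize}

\begin{theorem}[{\cite[Theorem 1.1 and Corollary 4.1]{CGS}}]\label{t_cgs}
Let $I\subseteq(0,1)\cap\Q$ be finite and let $p$ be sufficiently large in terms of $I$. Then every two dimensional klt pair with coefficients in $D(I)$ is strongly $F$-regular, and every log Fano pair $(\PP^1,\Delta)$ with coefficients in $D(I)$ is globally $F$-regular.
\end{theorem}

\begin{corollary}\label{c_cgs}
Let $I$ and $p$ be as in Theorem \ref{t_cgs}.
\begin{enumerate}
\item If $\Delta$ is a divisor on $\PP^1$ with coefficients in $D(I)\cup\{1\}$ and $\deg\Delta<2$, then $(\PP^1,\Delta)$ is globally $F$-split.
\item A globally $F$-split two dimensional log Fano pair $(S,\Delta)$ with coefficients in $D(I)$ is globally $F$-regular.
\end{enumerate}
\end{corollary}

\begin{proof}
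(1) We may assume that $\Delta$ has a point $z$ of coefficient one. For large $q$ there is $\theta$ such that $B_\theta\ge\Delta$ and $z$ has coefficient one in $B_\theta$. The residue of $\theta$ at $z$ is a nonzero constant, so a scalar multiple of $\theta$ is a splitting by (F2).

(2) Let $\theta$ be a splitting with $B_\theta\ge\Delta$. Then $H=B_\theta-\Delta$ is ample and $(S,\Delta+H)$ is globally $F$-split. On the affine surface $S\setminus\Supp H$ the pair is strongly $F$-regular by Theorem \ref{t_cgs}. These two properties imply global $F$-regularity by \cite[Theorem 3.9]{SS}.
\end{proof}

The next lemma is a well known form of inversion of adjunction (cf.\ \cite{HX,CTWa}).

\begin{lemma}\label{l_lift}
Let $(W,Z+\Theta)$ be a projective plt surface pair such that $Z=\lfloor Z+\Theta\rfloor$ is prime and $-(K_W+Z+\Theta)$ is ample. If $(Z,\Diff_Z\Theta)$ is globally $F$-regular, then $(W,Z+\Theta)$ is globally $F$-split.
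\end{lemma}

\begin{proof}
Choose an effective Weil divisor $E$, not containing $Z$, such that $E-K_W-Z$ is Cartier. Put $\Theta'=\Theta+(E+\Theta)/(p^s-1)$. Then $(p^s-1)(K_W+Z+\Theta')$ differs from $p^s(K_W+Z+\Theta)$ by a Cartier divisor. Hence for $s\gg0$ the divisor $-(K_W+Z+\Theta')$ is ample of Cartier index prime to $p$, and $(Z,\Diff_Z\Theta')$ is globally $F$-split. By Serre vanishing, for $e$ large and divisible a splitting of $(Z,\Diff_Z\Theta')$ is the residue of a section $\theta$ of $(1-q)(K_W+Z+\Theta')$. By (F2), $\theta$ is a splitting.
\end{proof}

We also use the two dimensional case of Hara's lemma.

\begin{lemma}[{\cite[Proposition 3.6]{Hara98b}}]\label{l_hara}
Let $V$ be a smooth projective surface, $E$ a simple normal crossing divisor, and $M$ a $\Q$-divisor whose fractional part is supported on $E$. Assume that the groups
\[
H^0(\Omega^1_V(\log E)(\lfloor M\rfloor)),\quad H^1(\Omega^1_V(\log E)(\lfloor pM\rfloor)),\quad H^0(\Omega^2_V(\log E)(\lfloor pM\rfloor))
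\]
vanish. Then the Frobenius map $H^2(V,\lfloor M\rfloor)\to H^2(V,\lfloor pM\rfloor)$ is injective.
\end{lemma}

\subsection{Log del Pezzo and log Calabi--Yau surfaces}\label{ss_surf}

Let $Y$ be a projective surface \emph{of Fano type}, meaning that some klt pair $(Y,\Omega)$ has $-(K_Y+\Omega)$ nef and big. Then $Y$ is rational and $\Q$-factorial, and its effective cone is rational polyhedral. We can run a minimal model program for any divisor on $Y$, the outcome is again of Fano type, and nef divisors are semiample \cite{Tan}.

We use one consequence of the negativity lemma repeatedly. If $-(K_Y+\Omega)$ is nef and $\mu\colon Y\to W$ is birational, then the log discrepancies of $(W,\mu_*\Omega)$ are at least those of $(Y,\Omega)$. We also use that a surface pair $(W,Z+\Theta)$ is plt near $Z$ if and only if the different on the normalization of $Z$ has coefficients less than one \cite[\S4.1]{Kol13}.

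\begin{theorem}[{\cite{Ale}, \cite[\S3]{CTWa}}]\label{t_bounded}
Let $J\subseteq[0,1)\cap\Q$ be finite and let $\varepsilon>0$. Consider the two dimensional log Fano pairs, over all algebraically closed fields, with coefficients in $J$ and all log discrepancies at least $\varepsilon$. They occur as geometric fibres of a projective family of pairs over a scheme of finite type over $\Z$. If $p$ is sufficiently large in terms of $J$ and $\varepsilon$, they are globally $F$-regular.
\end{theorem}

\begin{theorem}[{\cite[\S3.1]{Jia}}]\label{t_index}
Let $J\subseteq[0,1]\cap\Q$ satisfy the descending chain condition. There are integers $n(J)>0$ and $p(J)$ such that $n(J)(K_W+B)\sim0$ for every projective log canonical surface pair $(W,B)$ of characteristic $p>p(J)$ with $K_W+B\equiv0$ and coefficients in $J$.
\end{theorem}

\begin{corollary}\label{c_acc}
Let $I\subseteq(0,1)\cap\Q$ be finite. There is $\varepsilon>0$ such that the following holds for all sufficiently large $p$. Let $(W,\Theta+bZ)$ be a projective log canonical surface pair with $K_W+\Theta+bZ\equiv0$, where $\Theta$ has coefficients in $D(I)$, $Z$ is a curve not contained in $\Supp\Theta$, and $b>1-\varepsilon$ is rational. Then $b=1$.
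\end{corollary}

\begin{proof}
Otherwise there are such pairs in characteristics $p_i\to\infty$ with $b_i<1$ and $b_i\to1$. This contradicts Theorem \ref{t_index} for $J=D(I)\cup\{b_i\}_i$.
\end{proof}

\subsection{Koll\'ar components and normalized volumes}\label{ss_kollar}

Let $(X,B)$ be a three dimensional klt pair and let $x\in X$ be a closed point.

\begin{definition}[Normalized volume, \cite{Li}]\label{d_vol}
For a prime divisor $E$ over $X$ with centre $x$, put
\[
\vol(E)=\limsup_{m\to\infty}\frac{\operatorname{length}\big(\O_{X,x}/\{u\mid \ord_E(u)\ge m\}\big)}{m^3/6}.
\]
The \emph{normalized volume} $\nvol(x,X,B)$ is the infimum of $a(E,X,B)^3\vol(E)$ over all such $E$.
\end{definition}

Allowing all real valuations can only decrease the infimum, so Theorem \ref{t_main} holds for that definition as well.

A \emph{Koll\'ar component} over $x$ is given by a projective birational morphism $f\colon X'\to X$ from a normal variety, which is an isomorphism over $X\setminus\{x\}$, such that $S=f^{-1}(x)$ is a prime divisor, $-S$ is $\Q$-Cartier and $f$-ample, and $(X',S+f_*^{-1}B)$ is plt. Since $p>5$, Koll\'ar components exist and are normal: Xu's construction \cite[Lemma 1]{Xu} applies by the three dimensional minimal model program (see \cite{HX}, \cite[\S2]{GNT}, \cite{HW}). Write
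\[
K_S+\Delta=(K_{X'}+S+f_*^{-1}B)|_S,\qquad A=a(S,X,B),\qquad L=-S|_S .
\]
Here $L$ is the $\Q$-divisor obtained by restricting a Weil divisor which is linearly equivalent to $-S$ and does not contain $S$.

\begin{definition}\label{d_comp}
A $\Q$-divisor $L$ on a surface $S$ is \emph{compatible} with a boundary $\Delta=\sum\delta_GG$ if for each curve $G$ there is an integer $m_G\ge1$ such that $m_GL$ has integral coefficient at $G$ and $m_G(1-\delta_G)\le1$. It is \emph{strictly compatible} if the $m_G$ can be chosen with $m_G(1-\delta_G)=1$.
\end{definition}

\begin{lemma}\label{l_kollar}
With the notation above:
\begin{enumerate}
\item $(S,\Delta)$ is log Fano, $-(K_S+\Delta)\sim_\Q AL$, and $A^3\vol(S)=A\,(K_S+\Delta)^2$.
\item If $B$ has coefficients in $D(I)$, then so does $\Delta$.
\item $L$ is compatible with $\Delta$, and strictly so if $B$ has standard coefficients.
\item If $(S,\Delta)$ is globally $F$-regular, then $(X,B)$ is strongly $F$-regular at $x$.
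\end{enumerate}
\end{lemma}

\begin{proof}
We have $K_{X'}+S+f_*^{-1}B=f^*(K_X+B)+AS$, and $\vol(S)=L^2$ because $-S$ is $f$-ample. This gives (1), and (2) was recalled after Definition \ref{d_hyper}.

For (3), let $G\subset S$ be a curve. By the description of plt surface germs \cite[\S3.3]{Kol13}, there is an integer $m$ such that $m$ times any Weil divisor on $X'$ is Cartier at the generic point of $G$, and
\[
1-\delta_G=\Big(1-\sum k_ib_i\Big)\Big/m,
\]
where the $b_i$ are the coefficients of $B$ and the $k_i\ge0$ are integers. So we may take $m_G=m$. If the $b_i$ are standard, then $\sum k_ib_i<1$ is of the form $1-1/j$, and we take $m_G=mj$.

Finally, (4) is \cite[Propositions 2.11 and 2.12]{CGS}.
\end{proof}

\section{Uniform bounds for plt Calabi--Yau surfaces}\label{s_cy}

\begin{definition}
A \emph{Calabi--Yau triple of index $n$} is a triple $(W,Z,\Theta)$ such that $(W,Z+\Theta)$ is a projective plt surface pair, $Z=\lfloor Z+\Theta\rfloor$ is an ample prime divisor, and $n(K_W+Z+\Theta)\sim0$.
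\end{definition}

The pair $(W,Z+\Theta)$ need not be globally $F$-split. We show that it becomes so after lowering the coefficient of $Z$ by an amount of order $1/p$.

\begin{proposition}\label{p_triple}
For each $n$ there are positive integers $h$ and $\ell$ such that, if $p$ is sufficiently large in terms of $n$, every Calabi--Yau triple $(W,Z,\Theta)$ of index $n$ satisfies:
\begin{enumerate}
\item $Z^2\le\ell$;
\item $\ell$ annihilates the torsion subgroup of $\Cl(W\setminus Z)$;
\item $(W,\Theta+(1-h/p)Z)$ is globally $F$-split.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to show that any sequence of such triples, whose characteristics tend to infinity, has a subsequence on which (1)--(3) hold with fixed $h$ and $\ell$.

The pairs $(W,\Theta+\frac12Z)$ are log Fano, with coefficients in a fixed finite set and log discrepancies at least $1/(2n)$. By Theorem \ref{t_bounded} they are geometric fibres of a family of finite type over $\Z$. After passing to a subsequence, we may assume that the base $T$ is integral and that each proper closed subset of $T$ contains only finitely many terms of the sequence. Then the generic point of $T$ has characteristic zero.

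We may shrink $T$ and replace it by a finite cover. Thus we may assume that the family has a simultaneous log resolution $\nu\colon V\to W$, such that the components of
\[
E=\operatorname{Exc}(\nu)\cup\Supp\nu^{-1}_*(Z+\Theta)
\]
have geometrically irreducible fibres over $T$. All intersection numbers among these components and $K_V$ are constant, and we may assume that the coefficients of $\Theta$ are constant. In particular (1) holds.

The surface $V$ is rational and $\Cl(W\setminus Z)=\Pic(V)/\Lambda$, where $\Lambda$ is generated by $Z$ and the exceptional curves. The determinant of the intersection form on $\Lambda$ is constant, and it is nonzero because $Z$ is ample on $W$. It is divisible by the order of the torsion of $\Pic(V)/\Lambda$. This proves (2).

Write $N=K_V+B=\nu^*(K_W+Z+\Theta)$. The coefficients of $B$ are constant in the family. All of them except that of $Z$ are less than one. The line bundle $\O_V(nN)$ is trivial on a dense set of fibres, so after shrinking $T$ it is trivial on the family. We may also fix an exceptional $\Q$-divisor $F$ such that $H=\nu^*Z-F$ is ample on all fibres.

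For small $s>0$, the divisor $\lfloor N-sH\rfloor$ does not depend on $s$ and has the form $K_V-G$, with $G$ effective and exceptional. Its negative is big. By the Bogomolov--Sommese vanishing theorem on the geometric generic fibre and semicontinuity, we may assume that on all fibres
\begin{equation}\label{eq_bs}
H^0\big(V,\Omega^1_V(\log E)(K_V-G)\big)=0.
\end{equation}
The linear equivalence class of $\lfloor jN\rfloor$ depends only on $j$ modulo $n$. By relative Serre vanishing and duality, there is an integer $h_0>0$ such that $h_0H$ is integral and, on all fibres,
\begin{equation}\label{eq_serre}
H^b\big(V,\Omega^a_V(\log E)(\lfloor jN\rfloor-ih_0H)\big)=0
\end{equation}
for all $b\le1$, $a\ge0$, $j\in\Z$ and $i\ge1$.

Now take a term of the sequence with $p$ large, and put $s=h_0/p$ and $M=N-sH$. By \eqref{eq_bs} and \eqref{eq_serre}, Lemma \ref{l_hara} applies to $p^eM$ for every $e\ge0$. Dually,
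\[
\mathcal C^e\colon H^0\big(V,\omega_V(-\lfloor qM\rfloor)\big)\to H^0\big(V,\omega_V(G-K_V)\big)
\]
is surjective for all $e$. If $K_V=\Div(\omega)$, then $\omega$ lies in the target, so $\omega=\mathcal C^e(u\omega)$ with $\Div(u\omega)\ge\lfloor qM\rfloor$. Hence $\theta=u\,\omega^{1-q}$ is a splitting with $\Div(\theta)\ge\lfloor q(B-sH)\rfloor$. If $q\equiv1\pmod n$ is large, we obtain on $W$
\[
\Div(\theta)\ge (q-1)\Theta+\lfloor q(1-s)\rfloor Z\ge(q-1)\big(\Theta+(1-2s)Z\big).
\]
Thus (3) holds with $h=2h_0$.
\end{proof}

For index one we can be precise. Put
\[
h_1=6,\qquad h_2=4,\qquad h_3=3,\qquad h_d=2\quad(4\le d\le9).
\]
Then $d\,h_d^2\le36$ for all $d$, and this is the origin of the constant in Theorem \ref{t_main}.

\begin{proposition}\label{p_duval}
Let $p$ be sufficiently large. Let $W$ be a del Pezzo surface of degree $d$ with Du Val singularities, and let $Z\in|-K_W|$ be a smooth curve. Then $(W,(1-s)Z)$ is globally $F$-split for every rational $s$ with $h_d/p<s\le1$.
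\end{proposition}

\begin{proof}
If $d>4$, blow up $d-4$ points of $Z$ and pass to the anticanonical model. This is a Du Val del Pezzo surface of degree $4$, and the contracted curves are disjoint from $Z$. By (F1), the statement for this surface implies the statement for $W$. So we assume $d\le4$.

Let $R=\bigoplus_m H^0(W,-mK_W)$, let $t\in R_1$ define $Z$, and let $\bar R=R/tR$. By \cite{HiW}, for $d=1,2,3$ the ring $R$ is a hypersurface of degree $6,4,3$ in variables of degrees $(1,1,2,3)$, $(1,1,1,2)$, $(1,1,1,1)$ respectively, and for $d=4$ it is a complete intersection of two quadrics. We may take $t$ as one of the variables. The ring $\bar R$ is the section ring of the elliptic curve $Z$ with respect to $\O_Z(Z)$, so it has an isolated singularity. Let $J\subset\bar R$ be its Jacobian ideal. We claim that
\begin{equation}\label{eq_jac}
(\bar R/J)_j=0\qquad\text{for }j>h_d.
\end{equation}
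If $d\le3$, then $\bar R$ is a hypersurface of degree $h_d$ in three variables whose degrees add up to $h_d$. So $\bar R/J$ is an Artinian complete intersection with socle in degree $3h_d-2h_d=h_d$. If $d=4$, we may write the equations of $\bar R$ as $\sum x_i^2=\sum\lambda_ix_i^2=0$ with distinct $\lambda_i$. Then $J$ contains every $x_ix_j$ with $i\ne j$, hence every cubic monomial. This proves \eqref{eq_jac}.

Let $\eta$ generate the socle of $H^3_\m(R)$, which is $H^2(W,K_W)$ in degree $-1$. By duality, $\O_W\to F^e_*\O_W(jZ)$ splits if and only if $t^jF^e(\eta)\ne0$. We have $F(\eta)\ne0$ by Theorem \ref{t_bounded}, and $t^pF(\eta)=F(t\eta)=0$. Let $\kappa$ be the least integer with $t^\kappa F(\eta)=0$, so that $1\le\kappa\le p$. If $\kappa=p$, then $(W,Z)$ is globally $F$-split and we are done. Assume $\kappa<p$ and put $\xi=t^{\kappa-1}F(\eta)$.

Any derivation $\partial$ of $R$ acts on $H^3_\m(R)$ and kills $F(\eta)$. Applying it to $t^\kappa F(\eta)=0$ gives $\partial(t)\,\xi=0$. Consider the derivations obtained by adding a row of partial derivative operators to the Jacobian matrix of $R$ and taking a maximal minor which includes the column of $t$. For these, the elements $\partial(t)$ generate $J$ modulo $t$. Thus $\xi$ is annihilated by $t$ and by $J$.

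The annihilator of $t$ in $H^3_\m(R)$ is identified with $H^2_\m(\bar R)$, and $\xi$ corresponds to a nonzero element of degree $\kappa-p$. By graded duality this is a nonzero functional on $(\bar R/J)_{p-\kappa}$. Hence $p-\kappa\le h_d$ by \eqref{eq_jac}.

Under the same identification, the Frobenius of $H^2_\m(\bar R)$ corresponds to $t^{p-1}F$. It is injective in negative degrees: for a line bundle $\mathcal N$ of negative degree on $Z$, the kernel of $H^1(\mathcal N)\to H^1(\mathcal N^p)$ is a subquotient of $H^0(\omega_Z\otimes\mathcal N^p)=0$. Applying $t^{p-1}F$ repeatedly to $\xi$, we get
\[
t^{\,p^{e-1}\kappa-1}F^e(\eta)\ne0\qquad\text{for all }e\ge1 .
\]
Since $(p^{e-1}\kappa-1)/(q-1)$ tends to $\kappa/p\ge1-h_d/p>1-s$, the proposition follows.
\end{proof}

\begin{corollary}\label{c_36}
Let $p$ be sufficiently large and let $(W,Z,\Theta)$ be a Calabi--Yau triple. Let $\pi\colon W'\to W$ be a finite Galois cover of degree $\rho$ prime to $p$, with $W'$ normal, and put $Z'=\pi^{-1}(Z)_{\rm red}$. Assume that
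\[
K_{W'}+Z'=\pi^*(K_W+Z+\Theta)\qquad\text{and}\qquad K_{W'}+Z'\sim0 .
\]
If $\tau\in(0,1]\cap\Q$ and $(W,\Theta+(1-\tau)Z)$ is not globally $F$-split, then $\rho\,\tau^2Z^2\le36/p^2$.
\end{corollary}

\begin{proof}
The pair $(W',Z')$ is plt \cite[Corollary 2.43]{Kol13}, and $Z'$ is connected because it supports an ample divisor. So $Z'$ is a smooth irreducible curve. Exceptional divisors have positive integral log discrepancy with respect to $(W',Z')$. Hence $W'$ is a Du Val del Pezzo surface, of degree $d=(Z')^2$.

Write $\pi^*Z=\iota Z'$, so that $\rho Z^2=\iota^2d$ and
\[
\pi^*\big(K_W+\Theta+(1-\tau)Z\big)=K_{W'}+(1-\iota\tau)Z'.
\]
Suppose that $\iota\tau>h_d/p$. By Proposition \ref{p_duval} there is a splitting $\theta'$ on $W'$ with $B_{\theta'}\ge(1-\iota\tau)Z'$. The average of $\theta'$ over the Galois group has the same properties. By (F3) it descends to a splitting $\theta$ on $W$ with $B_\theta\ge\Theta+(1-\tau)Z$, a contradiction. Therefore $\rho\tau^2Z^2=d(\iota\tau)^2\le d\,h_d^2/p^2\le36/p^2$.
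\end{proof}

\section{Log del Pezzo pairs which are not globally $F$-regular}\label{s_dp}

In this section we prove Theorem \ref{t_dp}, together with the following refinement, which is what the local problem requires.

\begin{theorem}\label{t_refined}
In the situation of Theorem \ref{t_dp}, the constants $p_0$ and $C$ can be chosen so that the following also holds. If $L$ is compatible with $\Delta$ and $-(K_S+\Delta)\sim_\Q AL$ for a positive rational number $A$, then
\[
A\,(K_S+\Delta)^2\le C/p^2 .
\]
If $L$ is strictly compatible with $\Delta$, then $A\,(K_S+\Delta)^2\le36/p^2$.
\end{theorem}

For the rest of the section we fix $I$ and assume that $p$ is sufficiently large in terms of $I$. We fix a two dimensional log Fano pair $(S,\Delta)$ with coefficients in $D(I)$ which is not globally $F$-regular. By Corollary \ref{c_cgs}(2), \emph{it is not globally $F$-split}.

Given a prime divisor $Z$ over $S$, let $g\colon Y\to S$ be the morphism which extracts only $Z$, or the identity if $Z$ is a curve on $S$. With $a=a(Z,S,\Delta)$, write
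\[
K_Y+\Theta+(1-a)Z=g^*(K_S+\Delta).
\]
Then $\Theta$ has coefficients in $D(I)\setminus\{1\}$. For a birational morphism $\mu\colon Y\to W$, the subscript $W$ denotes push-forward. We note the following consequence of (F1).

\begin{itemize}
\item[$(*)$] If $\mu$ does not contract $Z$ and $\mu^*(K_W+Z_W+\Theta_W)\ge K_Y+Z+\Theta$, then $(W,Z_W+\Theta_W)$ is not globally $F$-split.
\end{itemize}

\noindent Indeed, a splitting with $B_\theta\ge Z_W+\Theta_W$ on $W$ would satisfy $B_\theta\ge Z+\Theta$ on $Y$, hence $B_\theta\ge\Delta$ on $S$.

\begin{proposition}\label{p_weak}
The pair $(S,\Delta)$ is weakly exceptional.
\end{proposition}

\begin{proof}
Otherwise some effective divisor $\Q$-linearly equivalent to $-(K_S+\Delta)$ has log canonical threshold less than one. By tie-breaking, as in the proof of \cite[Proposition 2.13]{CGS}, we find $D'\ge0$ such that $-(K_S+\Delta+D')$ is ample and $(S,\Delta+D')$ is log canonical with exactly one log canonical place $Z$. Write
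\[
K_Y+Z+\Theta+\Gamma'=g^*(K_S+\Delta+D').
\]
Then $\Gamma'\ge0$, the pair $(Y,Z+\Theta+\Gamma')$ is plt, and $P=-(K_Y+Z+\Theta)$ is big. For small $\lambda>0$, the boundary
\[
\Omega=(1-\lambda)(Z+\Theta+\Gamma')+\lambda\big(\Theta+(1-a)Z\big)\ge\Theta
\]
is klt and $-(K_Y+\Omega)$ is nef and big. So $Y$ is of Fano type.

Let $\mu\colon Y\to W$ be the ample model of $P$. Then $P_W$ is ample and $P\ge\mu^*P_W$. If $\mu$ contracted $Z$, this inequality would give $a(Z,W,\Theta_W)\le0$, which is impossible because $(W,\Omega_W)$ is klt. So $Z$ is not contracted, and $(W,Z_W+\Theta_W)$ is plt by \S\ref{ss_surf}. The pair $(Z_W,\Diff\Theta_W)$ is a log Fano curve with coefficients in $D(I)$. By Theorem \ref{t_cgs} and Lemma \ref{l_lift}, $(W,Z_W+\Theta_W)$ is globally $F$-split. This contradicts $(*)$.
\end{proof}

Let $n=n(D(I)\cup\{1\})$ be given by Theorem \ref{t_index}. We may assume $n\ge2$.

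\begin{proposition}\label{p_structure}
There are a prime divisor $Z$ over $S$ with $a<1$, an effective divisor $D\sim_\Q-(K_S+\Delta)$, and a birational morphism $\mu\colon Y\to W$ not contracting $Z$, such that:
\begin{enumerate}
\item $g^*D=aZ+\Gamma$, where $\Gamma\ge0$ is $\mu$-exceptional and $\Supp\Gamma$ contains every $\mu$-exceptional curve lying over $Z_W$;
\item $K_Y+Z+\Theta+\Gamma=g^*(K_S+\Delta+D)=\mu^*(K_W+Z_W+\Theta_W)$;
\item $(W,Z_W,\Theta_W)$ is a Calabi--Yau triple of index $n$, and $(Z_W,\Diff\Theta_W)$ is not globally $F$-split.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\varepsilon\in(0,1/3)$ as in Corollary \ref{c_acc}. The set of finite sums of elements of $D(I)$ satisfies the descending chain condition, so we may assume that it does not meet $(0,2\varepsilon)\cup(1,1+\varepsilon)$. By Theorem \ref{t_bounded}, applied to $J=D(I)\cap[0,1-\varepsilon]$, there is a prime divisor $Z$ over $S$ with $a<\varepsilon$. The corresponding surface $Y$ is of Fano type.

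Let $t>0$ be the largest number for which $Q=-g^*(K_S+\Delta)-tZ$ is pseudo-effective. It is rational. Choose $0\le\Gamma\sim_\Q Q$. By maximality $Z\not\subseteq\Supp\Gamma$. Put $D=g_*(tZ+\Gamma)$, so that $g^*D=tZ+\Gamma$, and put $b=1-a+t$. Then
\[
Q=-(K_Y+\Theta+bZ),\qquad K_Y+\Theta+bZ+\Gamma=g^*(K_S+\Delta+D)\sim_\Q0 .
\]
By Proposition \ref{p_weak} the pair $(Y,\Theta+bZ+\Gamma)$ is log canonical. In particular $1-\varepsilon<b\le1$.

Run a $Q$-minimal model program $\mu_1\colon Y\to W_1$. It contracts only components of $\Gamma$. We denote push-forward to $W_1$ by the subscript $1$. The divisor $Q_1$ is semiample and not big, $Q_1+tZ_1$ is big, and $(W_1,\Theta_1+bZ_1)$ is log canonical.

\smallskip
\emph{Step 1: $Q_1\equiv0$.} Otherwise $Q_1$ defines a fibration $f\colon W_1\to T=\PP^1$, and $Z_1$ is horizontal. The generic fibre is a regular conic, which is smooth as $p>2$. For a general fibre $F$ we have
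\[
b\,Z_1\cdot F+\Theta_1\cdot F=2 .
\]
So $Z_1\cdot F\in\{1,2\}$, and the choice of $\varepsilon$ forces $b=1$. Then $\Theta_1\cdot F\le1$, with equality if $\Theta_1$ has a horizontal component. It follows that the horizontal coefficients of $\Theta_1$ are bounded away from $1$, so they lie in a finite set depending only on $I$. Let $m$ be an even common denominator for this set. We may assume $p\nmid m$.

There is a rational $m$-canonical form $\sigma$ on $W_1$ such that $\Div(\sigma)+m(Z_1+\Theta_1)$ is vertical. This divisor is numerically equivalent to $-mQ_1$, so
\[
\Div(\sigma)=-m(Z_1+\Theta_1+f^*P)
\]
for a $\Q$-divisor $P$ of positive degree on $T$.

Let $\pi\colon Z^\nu\to T$ be the induced map from the normalization of $Z_1$. We claim that the residue of $\sigma$ along $Z_1$ equals $\pi^*\sigma_T$ for a rational $m$-canonical form $\sigma_T$ on $T$. This is clear if $\deg\pi=1$. If $\deg\pi=2$, then $\Theta_1$ is vertical, and over $k(Z^\nu)$ the generic fibre is a projective line on which $Z_1=\{0,\infty\}$. In a coordinate $u$, the form $\sigma$ is $(du/u)^m$ times a form from $Z^\nu$. As $m$ is even, the residues at $0$ and $\infty$ agree. They are exchanged by the Galois involution, which proves the claim.

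Define $\Delta_T$ by $\Div(\sigma_T)=-m(\Delta_T+P)$. Then $\deg\Delta_T<2$ and
\[
K_{Z^\nu}+\Diff\Theta_1=\pi^*(K_T+\Delta_T).
\]
By the Hurwitz formula, each coefficient of $\Delta_T$ is of the form $\delta$ or $(1+\delta)/2$, where $\delta$ is a coefficient of $\Diff\Theta_1$. So it lies in $D(I)\cup\{1\}$. By Corollary \ref{c_cgs}(1) there is a splitting $\theta_T$ with $B_{\theta_T}\ge\Delta_T$, and we may assume $m\mid q-1$. Write $\theta_T=v\,\sigma_T^{(1-q)/m}$ with $v\in k(T)$. Then $\Div(v)+(q-1)P\ge0$. Therefore $\theta=v\,\sigma^{(1-q)/m}$ satisfies $B_\theta\ge Z_1+\Theta_1$, and its residue along $Z_1$ is $\pi^*\theta_T$. By (F2) and (F3), $\theta$ is a splitting. Since $Q\ge\mu_1^*Q_1$, this contradicts $(*)$.

\smallskip
\emph{Step 2: construction of $W$.} Now $K_{W_1}+\Theta_1+bZ_1\equiv0$, so $b=1$ by Corollary \ref{c_acc}. That is, $t=a$. Also $\Gamma_1=0$, so $\Supp\Gamma$ is exactly the exceptional locus of $\mu_1$. The irreducible curve $Z_1$ is big, hence nef and semiample. Let $W_1\to W$ be its ample model. This morphism is an isomorphism over a neighbourhood of $Z_W$. So the composite $\mu\colon Y\to W$ satisfies (1) and (2), and $Z_W$ is ample.

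By Theorem \ref{t_index} there is a rational $n$-canonical form $\sigma$ with $\Div(\sigma)=-n(Z_W+\Theta_W)$. For $q\equiv1\pmod n$ put $\theta=\sigma^{(1-q)/n}$. By $(*)$ and (F2) we have $\phi_{\theta_Z}(1)=\phi_\theta(1)=0$. Up to a scalar, $\theta_Z$ is the only form of its weight on the normalization $Z^\nu$ of $Z_W$ whose divisor is at least $(q-1)\Diff\Theta_W$. Hence $(Z^\nu,\Diff\Theta_W)$ is not globally $F$-split. By (F2) again, $\Diff\Theta_W$ has no point of coefficient one. Thus $(W,Z_W+\Theta_W)$ is plt near $Z_W$. Away from $Z_W$ it is klt, since $(W,\Theta_W+(1-a)Z_W)$ is klt by \S\ref{ss_surf}. This proves (3).
\end{proof}

We keep the notation of Proposition \ref{p_structure}, and let $h$ and $\ell$ be given by Proposition \ref{p_triple}. By parts (2) and (3) of Proposition \ref{p_structure}, the coefficients of $\Theta+\Gamma$ lie in $\frac1n\Z\cap[0,1)$. Hence those of $\Theta$ lie in the finite set $D(I)\cap[0,1-\frac1n]$. So there is $\gamma_0>0$, depending only on $I$, such that all nonzero coefficients of $\Gamma$ are at least $\gamma_0$.

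The curves in $\Gamma$ may have arbitrarily large multiplicity in $\mu^*Z_W$, and this is why $S$ is unbounded. To compare $S$ with $W$, define
\[
\tau=\max\{s\ge0\mid g^*D\ge s\,\mu^*Z_W\}.
\]
By Proposition \ref{p_structure}(1) we have $0<\tau\le a$, with $\tau=a$ if $\Gamma=0$.

\begin{lemma}\label{l_tau}
Put $c=n\ell/\gamma_0$. Then:
\begin{enumerate}
\item $(W,\Theta_W+(1-\tau)Z_W)$ is not globally $F$-split, and so $\tau<h/p$;
\item $a(1-c\tau)\le\tau$;
\item $(K_S+\Delta)^2\le a^2Z_W^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\theta$ is a splitting with $B_\theta\ge\Theta_W+(1-\tau)Z_W$ on $W$. On $Y$ we get
\[
B_\theta\ge Z+\Theta+\Gamma-\tau\mu^*Z_W\ge Z+\Theta+\Gamma-g^*D=\Theta+(1-a)Z .
\]
Then $(S,\Delta)$ is globally $F$-split, a contradiction. The bound on $\tau$ follows from Proposition \ref{p_triple}(3).

(2) We may assume $\tau<a$. Then there is a component $G$ of $\Gamma$, with coefficient $\gamma$ in $\Gamma$ and coefficient $M$ in $\mu^*Z_W$, such that $\gamma=\tau M$. Since $g^*D$ is semiample, we can choose $0\le H\sim_\Q g^*D$ containing neither $Z$ nor $G$. Then $H_W\sim_\Q aZ_W$. The divisors $\mu^*H_W-H$ and $a\mu^*Z_W-g^*D$ are $\mu$-exceptional and numerically equivalent, hence equal. Thus
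\[
\ord_G(H_W)=aM-\gamma=(a-\tau)M .
\]
The coefficients of $\Diff\Theta_W$ are at most $1-1/n$. So $(W,Z_W+\Theta_W+\lambda H_W)$ is plt near $Z_W$ whenever $\lambda\,H_W\cdot Z_W<1/n$. The centre of $G$ lies on $Z_W$, and $a(G,W,Z_W+\Theta_W)\le1$. Therefore
\[
(a-\tau)M=\ord_G(H_W)\le n\,H_W\cdot Z_W=naZ_W^2\le na\ell .
\]
Since $1/M=\tau/\gamma\le\tau/\gamma_0$, we obtain $a-\tau\le ca\tau$.

(3) The volume of $g^*D$ is at most the volume of $\mu_*g^*D=aZ_W$.
\end{proof}

Now let $L$ and $A$ be as in Theorem \ref{t_refined}, with integers $m_G$ as in Definition \ref{d_comp}. We have $L-D/A\sim_\Q0$. Let $r$ be the least positive integer such that $r(L-D/A)$ is a principal divisor, say
\[
r(L-D/A)=\Div_S(u).
\]

\begin{lemma}\label{l_index}
The integer $r$ divides $\ell\cdot n!$, and $A\le r$. If $\Gamma\ne0$, then $A\le(1-1/n)\,r$.
\end{lemma}

\begin{proof}
A curve $G\ne Z_W$ on $W$ is the transform of a curve on $S$ which is not a component of $D$. Its coefficient in $\Delta$ is at most $1-1/n$, so $m_G\le n$. Hence $\frac{n!}{r}\Div(u)$ is an integral divisor on $W\setminus Z_W$, and its class is torsion. By Proposition \ref{p_triple}(2) there is a rational function $v$ with $\frac{\ell\cdot n!}{r}\Div(u)=\Div(v)$ on $W\setminus Z_W$. The function $u^{\ell\cdot n!}/v^r$ has no zeros or poles outside the irreducible curve $Z_W$, so it is constant. Thus $\ell\cdot n!\,(L-D/A)=\Div_S(v)$, and $r$ divides $\ell\cdot n!$.

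Let $G\subset S$ be a component of $D$, with coefficient $d_G$ in $D$ and $\delta_G$ in $\Delta$. Both $m_Gr(L-D/A)$ and $m_GL$ are integral at $G$. So $m_Grd_G/A$ is a positive integer, and $A\le r\,m_Gd_G$. Since $\delta_G+d_G\le1$, we have $m_Gd_G\le m_G(1-\delta_G)\le1$. If $\Gamma\ne0$, take for $G$ a component of $\Gamma$. Then $\delta_G+d_G\le1-1/n$, so $m_Gd_G\le1-m_G/n\le1-1/n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t_dp} and \ref{t_refined}]
By Lemma \ref{l_tau}, for $p>2ch$ we have
\[
a\le2\tau<2h/p,\qquad (K_S+\Delta)^2\le4h^2\ell/p^2 .
\]
By Lemma \ref{l_index}, $A\le\ell\cdot n!$. Together with Propositions \ref{p_weak} and \ref{p_structure}, this proves all the assertions except those with the constant $36$.

Assume now that $\Delta$ has standard coefficients. For Theorem \ref{t_refined}, assume that $L$ is strictly compatible with $\Delta$ and let $r,u$ be as above. For Theorem \ref{t_dp}, put $r=1$ and $u=1$. Let $K=k(W)$, and let $\sigma=w\,\omega^n$, with $w\in K$ and $\omega\in\omega_K$, be a form with $\Div(\sigma)=-n(Z_W+\Theta_W)$. Let $\pi\colon W'\to W$ be the normalization of $W$ in
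\[
K'=K\big(u^{1/r},w^{1/n}\big).
\]
This is a Galois cover whose degree $\rho$ divides $rn$, so $\rho$ is prime to $p$. By the minimality of $r$, the function $u$ is not an $l$-th power in $K$ for any prime $l\mid r$. Hence $\rho\ge r$. If $\Gamma\ne0$, then $\Theta+\Gamma$ has a coefficient in $(0,1)$, so $w$ is not an $n$-th power in $K$ and $\rho\ge2$.

Let $G\ne Z_W$ be a curve on $W$, with coefficient $1-1/m_G$ in $\Theta_W$. The denominator of $\ord_G(w)/n$ is $m_G$. The denominator of $\ord_G(u)/r$ divides $m_G$ by strict compatibility. So the ramification index of $\pi$ over $G$ is $m_G$. With $Z'=\pi^{-1}(Z_W)_{\rm red}$, it follows that
\[
K_{W'}+Z'=\pi^*(K_W+Z_W+\Theta_W),\qquad \Div(w^{1/n}\omega)=-Z'.
\]
Corollary \ref{c_36} and Lemma \ref{l_tau} now give
\[
\rho\,(K_S+\Delta)^2\le\Big(\frac a\tau\Big)^2\rho\,\tau^2Z_W^2\le\Big(\frac a\tau\Big)^2\frac{36}{p^2}.
\]

If $\Gamma=0$, then $a=\tau$, and both theorems follow from $1\le\rho$ and $A\le r\le\rho$. If $\Gamma\ne0$, then both $1$ and $A$ are at most $(1-1/n)\rho$. Moreover $a/\tau\le(1-ch/p)^{-1}$ by Lemma \ref{l_tau}. So both theorems follow once $p$ is large enough that $(1-ch/p)^2\ge1-1/n$.
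\end{proof}

\section{Global to local}\label{s_local}

\begin{proof}[Proof of Theorem \ref{t_main}]
Let $p_0$ and $C$ be as in Theorem \ref{t_refined}. Assume that $p>p_0$ and that $(X,B)$ is not strongly $F$-regular at $x$. Let $S$ be a Koll\'ar component over $x$, with $\Delta$, $A$ and $L$ as in \S\ref{ss_kollar}. By Lemma \ref{l_kollar}, $(S,\Delta)$ is a log Fano pair with coefficients in $D(I)$ which is not globally $F$-regular, and $L$ is compatible with $\Delta$. Theorem \ref{t_refined} gives
\[
\nvol(x,X,B)\le A^3\vol(S)=A\,(K_S+\Delta)^2\le C/p^2 .
\]
If $B$ has standard coefficients, then $L$ is strictly compatible with $\Delta$, and we may replace $C$ by $36$.
\end{proof}

The proof also shows that, for $p>p_0$, every Koll\'ar component over a point at which $(X,B)$ is not strongly $F$-regular is one of the pairs described in Theorem \ref{t_dp}.

\section{On the sharpness of the bounds}\label{s_sharp}

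We first check that a weakly exceptional Koll\'ar component computes the normalized volume. In characteristic zero this is a special case of a theorem of Li and Xu \cite{LX}.

\begin{proposition}\label{p_exact}
In the notation of \S\ref{ss_kollar}, assume that $(S,\Delta)$ is weakly exceptional. Then $\nvol(x,X,B)=A\,(K_S+\Delta)^2$.
\end{proposition}

\begin{proof}
Let $0\ne u\in\m_x$, and put $H=\Div(u)$ and $\lambda=A/\ord_S(u)$. Then
\[
K_{X'}+S+f_*^{-1}(B+\lambda H)=f^*(K_X+B+\lambda H),
\]
and the restriction of $\lambda f_*^{-1}H$ to $S$ is $\Q$-linearly equivalent to $-(K_S+\Delta)$. So the induced pair on $S$ is log canonical. By log canonical inversion of adjunction for threefolds in characteristic $p>5$ \cite[Corollary 10.1]{BMP}, the pair $(X,B+\lambda H)$ is log canonical at $x$. Hence, for every divisor $E$ with centre $x$,
\[
\ord_S(u)\ge\frac{A}{a(E,X,B)}\,\ord_E(u).
\]
Comparing colengths of valuation ideals gives $a(E,X,B)^3\vol(E)\ge A^3\vol(S)$.
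\end{proof}

In the following examples $p\ge11$, $p\equiv5\pmod6$, and $\Phi=x^2+y^3+z^6$. We have
\[
\Phi^{p-1}\in(x^p,y^p,z^p).
\]
Indeed, a monomial $x^{2i}y^{3j}z^{6l}$ outside this ideal satisfies $i+j+l\le\frac{p-1}2+\frac{p-2}3+\frac{p-5}6=p-2$. By Fedder's criterion \cite{Fed}, the hypersurface $\Phi+w^N=0$ is not $F$-pure at the origin for any $N\ge p$.

\begin{example}[Equality in Theorem \ref{t_main}]\label{e_three}
Let $X=\Spec R$ with $R=k[x,y,z,w]/(\Phi+w^p)$. This is a normal isolated singularity, graded by $\deg(x,y,z,w)=(3p,2p,p,6)$. The $p$-th Veronese subring of $R$ is $k[x,y,z]$, so $S=\operatorname{Proj}R=\PP(3,2,1)$. The curve $Z=\{\Phi=0\}\in|-K_S|$ is smooth, lies in the smooth locus of $S$, and has $Z^2=6$.

In Demazure's description of normal graded rings, $R=\bigoplus_jH^0(S,\lfloor jL\rfloor)$, where $L\equiv Z/(6p)$ and the fractional part of $L$ is a multiple of $Z$ with denominator $p$. The weighted blow-up of the origin is $X'=\Spec_S\bigoplus_j\O_S(\lfloor jL\rfloor)$. The pair $(X',S)$ is \'etale locally a simplicial toric variety with one invariant divisor, so it is plt. Thus $S$ is a Koll\'ar component with
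\[
\Delta=(1-1/p)Z,\qquad -(K_S+\Delta)\sim_\Q Z/p,\qquad A=6,
\]
and $X$ is klt.

We check that $(S,\Delta)$ is weakly exceptional. Let $0\le D\sim_\Q Z/p$ and write $D=sZ+D'$ with $Z\not\subseteq\Supp D'$. Then $s\le1/p$ and $D'\cdot Z\le6/p<1$, so $(S,\Delta+D)$ is log canonical near $Z$. The pull-back of $D$ under the tame cover $\PP^2\to\PP(3,2,1)$ has degree $6/p<1$, so $(S,D)$ is klt. This settles the points outside $Z$.

By Proposition \ref{p_exact},
\[
\nvol(0,X)=6\cdot\frac6{p^2}=\frac{36}{p^2},
\]
and $X$ is not $F$-pure.
\end{example}

\begin{example}[The constant in Theorem \ref{t_dp}]
Let $m=(p+1)/6$, and give the hypersurface $\Phi+w^{p+1}=0$ the grading $(3m,2m,m,1)$. Its weighted blow-up is a Koll\'ar component $(S,\Delta)$, where
\[
S=\{\Phi+t^6=0\}\subset\PP(3,2,1,1),\qquad\Delta=(1-1/m)\{t=0\}.
\]
Here $S$ is a smooth del Pezzo surface of degree one, so
\[
(K_S+\Delta)^2=\frac1{m^2}=\frac{36}{(p+1)^2}.
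\]
By Lemma \ref{l_kollar}(4), $(S,\Delta)$ is not globally $F$-regular. Hence $36$ cannot be replaced by a smaller constant in Theorem \ref{t_dp}(3).
\end{example}

\end{document}
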